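# Unbounded Sobolev orbits for nonlinear wave equations on the circle with a smooth convolution potential

Claude

*Autonomous unpublished manuscript*

## 1. Introduction and results

We study real solutions of
$$u_{tt}-u_{xx}+V*u+u^p=0,\qquad x\in\mathbb R/2\pi\mathbb Z,\qquad p\text{ even}.\tag{1}$$
Here $V*$ multiplies the $j$-th Fourier coefficient by $V_j$. Let $\mathcal V$ be the set of smooth, real, even potentials with $V_0>0$, with the $C^\infty$ topology. Write $U=(u,u_t)$ and $X^s=H^s\times H^{s-1}$, so that $X^1$ is the energy space.

**Previous results.** Giuliani [7, Theorem 2.1] proved the following. Given $s>5/2$ (in our normalization), $\delta>0$ and $\Lambda>1$, take an even $p\ge p_0(s,\delta,\Lambda)$ and $V=1+\cos x+p^2\cos px$. Then (1) has a solution with $\|U(0)\|_{X^s}\le\delta$ whose norm grows by the factor $\Lambda$ in time $O_p(\|U(0)\|_{X^s}^{1-p})$. The growth is finite, and the equation depends on $\Lambda$.

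Arbitrarily large finite growth for a fixed equation is known for the cubic NLS on $\mathbb T^2$ [5], also with a convolution potential [8], and for some quasilinear equations on the circle [11, 12].

The problem of unbounded orbits was posed by Bourgain [2]. He had constructed such orbits for equations modified for that purpose, including a wave equation with a spectrally defined Laplacian [1]. Hani [9] obtained them for modified Schrödinger nonlinearities. Recently Chen obtained exponential growth for the cubic half-wave equation when $1/2<s<3/2$ [3], and unbounded orbits with subpolynomial growth for the cubic NLS on $\mathbb T^2$ [4].

To my knowledge, for a fixed equation (1) with smooth $V$, neither an unbounded orbit nor arbitrarily large finite growth from small data was known. We prove both.

**Theorem 1 (polynomial growth for all large times).** Let $p\ge4$ be even. There are constants $C_p$ and $s_p>4C_p$, and a dense subset of $\mathcal V$ consisting of entire functions, such that each $V$ in this subset has the following property. For every integer $s\ge s_p$ and every $\delta>0$, equation (1) has a solution $U\in C([0,\infty);X^s)$ with $\|U(0)\|_{X^s}<\delta$ and
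$$t^{s/4-C_p}\lesssim\|U(t)\|_{X^s}\lesssim t^{s/4}\qquad\text{for all large }t.$$
More generally, $\|u(t)\|_{H^{s'}}\gtrsim t^{s'/2-s/4-C_p}$ for all real $s'\in(s/2+2C_p,s]$. The implicit constants depend on the solution.

If $s$ and $\delta$ are fixed in advance, the conclusion holds for a dense set of trigonometric polynomials $V\in\mathcal V$.

**Theorem 2 (every potential, every even power, every $s>1$).** Let $p\ge2$ be even, $V\in\mathcal V$ and $s>1$. There is $C=C(p,s,V)$ such that the following holds. Suppose $\Lambda\ge2$, $A>0$ and $N\in\mathbb N$ satisfy
$$\vartheta:=A^{(p-1)/2}+A^{1-p}\sup_{j\ne0}|V_{Nj}|\le\exp\big(-C\Lambda^{\frac{p+1}{s-1}}\big).$$
Then the solution with $U(0)=A(\sin Nx,N\cos Nx)$ satisfies
$$\|U(T)\|_{X^s}\ge\Lambda\|U(0)\|_{X^s}\qquad\text{for some }T\le C\Lambda^{\frac{p+1}{s-1}}NA^{1-p}.$$

For Giuliani's potential, fix $N>p$ and let $A\to0$. This gives any growth factor, with the same power $\|U(0)\|_{X^s}^{1-p}$ in the time bound and no largeness condition on $p$. For general $V$, taking $A=\delta N^{-s}$ and $N\to\infty$ gives growth from arbitrarily small to arbitrarily large norm.

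Theorem 1 replaces finite growth by divergence, for a single equation whose potential may be arbitrarily close to Giuliani's. It does not cover every $V$, the power $p=2$, or small $s$, and its data are not claimed to be $C^\infty$.

**Method.** Theorem 2 uses approximation by a resonant system, as in [6, 7]. The odd solutions of that system form an infinite-dimensional analogue of Giuliani's diffusion channels.

For Theorem 1 we construct small waves travelling exactly at speed one. The equation linearized at such a wave has a solution that decays in $X^1$ while moving to frequencies of order $t^{1/2}$. A polynomial resolvent bound lets us correct it to a nonlinear solution. Prescribing the behaviour at infinite time is a classical idea, also used in [3].

**Notation and coordinates.** We write $\|\cdot\|$ and $(\cdot,\cdot)$ for the $L^2$ norm and inner product, and $\langle f\rangle$ for the mean. Put
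$$u=Av(\tau,y),\qquad y=N(x+t),\qquad \tau=\frac{A^{p-1}t}{2N}.$$
Then (1) becomes
$$\eta v_{\tau\tau}+v_{\tau y}+Kv+v^p=0,\qquad \eta=\frac{A^{p-1}}{4N^2},\tag{2}$$
where $Ke^{ijy}=k_je^{ijy}$ and $k_j=A^{1-p}V_{Nj}$. The function $v$ is $2\pi$-periodic. If $N$ is even, we may also take it $4\pi$-periodic, with $j\in\frac12\mathbb Z$. For fixed $A,N$, the $X^s$ norms of $U$ and $(v,v_\tau)$ are equivalent.

## 2. Proof of Theorem 2

Let $\partial^{-1}$ be the multiplier $1/(ij)$ for $j\neq0$, and zero on constants. Consider
$$z_\tau=-\partial^{-1}(z^p),\qquad z(0)=\sin y.$$
Since $p$ is even, this is an ODE in the space of odd $H^1$ functions. It conserves $\|z_y\|$. Thus $z$ is global and $|z(\tau,y)|\lesssim|y|^{1/2}$.

Integrating $z_{\tau y}=\langle z^p\rangle-z^p$ over $[0,\tau_*]\times[0,\ell]$ gives
$$\ell\int_0^{\tau_*}\langle z^p\rangle\,d\tau\lesssim \ell^{1/2}+\tau_*\ell^{1+p/2}.$$
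For $\tau_*\ge1$, take $\ell=\tau_*^{-2/(p+1)}$. We find $\tau_1\le\tau_*$ with $\|z(\tau_1)\|\lesssim\tau_*^{-1/(p+1)}$.

The data of the theorem correspond to $v(0)=\sin y$ and $v_\tau(0)=0$. Moreover $\eta\le\vartheta^2$, $k_0\ge V_0\vartheta^{-2}$, and $|k_j|\le\vartheta$ for $j\ne0$. Equation (2) conserves
$$\eta\|v_\tau\|^2+(Kv,v)+\frac2{p+1}\int v^{p+1}.$$
As long as $\|v-z\|_{H^1}\le1$, this gives $\|\eta v_\tau\|+|\langle v\rangle|\lesssim\vartheta$. The function $\tilde v=v-\langle v\rangle+\eta\partial^{-1}v_\tau$ therefore satisfies
$$\|\tilde v-v\|_{H^1}\lesssim\vartheta,\qquad \tilde v_\tau=-\partial^{-1}(Kv+v^p).$$
Gronwall's inequality yields $\|v-z\|_{H^1}\le C_0\vartheta e^{C_0\tau}$.

Take $\tau_*=C_1\Lambda^{(p+1)/(s-1)}$, with $C$ large compared with $C_1$. By continuity, $v$ exists on $[0,\tau_*]$, and
$$\|v(\tau_1)\|\lesssim\tau_*^{-1/(p+1)},\qquad\|v_y(\tau_1)\|\gtrsim1.$$
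At time $\tau_1$, interpolation gives
$$\||\partial_y|^sv\|\ge\|v_y\|^s\|v\|^{1-s}\gtrsim C_1^{(s-1)/(p+1)}\Lambda.$$
Since $\|U(0)\|_{X^s}\lesssim AN^s$, the theorem follows for large $C_1$. ∎

## 3. Waves travelling at speed one

From now on $p\ge4$ is even, $d=p+3$ and $D=2d+2$. Implicit constants may depend on all fixed parameters. It will matter that the *exponents* depend only on $p$ and, where shown, on the Sobolev indices.

Write $X=\cos y$. For small $\theta=(c,h_1,h_2,h_3)\in\mathbb R^4$, set
$$\psi=(X-c)(1+h)^{1/p},\qquad h=h_1X+h_2X^2+h_3X^3.$$
Then $\psi^p$ is an even trigonometric polynomial of degree at most $d$. Call $\theta$ *admissible* if
$$\langle\psi^{p-1}\rangle=0,\qquad c\ne0,\qquad\hat\psi_j\ne0\ \text{ for }|j|\le d.$$
For admissible $\theta$ and $\kappa\in(0,1]$, define $K$ on $4\pi$-periodic functions by
$$k_j=-\widehat{(\psi^p)}_j/\hat\psi_j\quad(j\in\mathbb Z,\ |j|\le d),\qquad k_{\pm1/2}=\kappa,\tag{3}$$
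and $k_j=0$ otherwise. Then $K\psi+\psi^p=0$, so $\psi$ is a stationary solution of (2) for every $\eta$.

**Lemma 3.** Every neighbourhood of $0$ contains a sequence of admissible parameters along which $k_0\to+\infty$ while all other $k_j$ stay bounded.

*Proof.* The part of $\psi$ that is linear in $\theta$ is
$$\psi^{(1)}=Xh/p-c=g_0+g_2\cos2y+g_4\cos4y+h_2X^3/p.$$
Here $(g_0,g_2,g_4)$ is an invertible linear function of $(c,h_1,h_3)$, with $g_4=h_3/(8p)$ and $c=-g_0+g_2-g_4$.

Put $m_j=\langle X^{p-2}\cos jy\rangle$. Then $m_2>0$ and $m_4\ge0$, with $m_4>0$ if $p\ge6$. The differentials of $\langle\psi\rangle$ and $\langle\psi^{p-1}\rangle$ at $0$ are $g_0$ and $(p-1)(m_0g_0+m_2g_2+m_4g_4)$. Hence $(\langle\psi\rangle,\langle\psi^{p-1}\rangle,h_2,h_3)$ are analytic coordinates near $0$.

Let $\Sigma$ be the surface on which the first two coordinates vanish. To first order on $\Sigma$,
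$$g_0=0,\qquad g_2=-\frac{m_4}{m_2}g_4,\qquad c=-\Big(1+\frac{m_4}{m_2}\Big)g_4,$$
and $h_1$ is a multiple of $h_3$. Thus $c\not\equiv0$ on $\Sigma$. We show that also $\hat\psi_j\not\equiv0$ on $\Sigma$ for $j\ge1$. This is clear for $j=1$.

For $j\ge3$, write $j=3n+1-i$ with $i\in\{0,1,2\}$, so that $n\ge i$. Terms of order less than $n$ in $\theta$ have degree less than $j$ in $X$. At order $n$, only $\binom{1/p}{n}Xh^n$ contributes to $\hat\psi_j$. On $\Sigma$ it gives the monomial $h_2^ih_3^{n-i}$ a nonzero coefficient.

For $j=2$ and $p\ge6$, use $g_2\not\equiv0$. If $p=4$ and $\hat\psi_2\equiv0$ on $\Sigma$, then $\langle X^2(\psi-X)\rangle=0$ there. Hence
$$0=\langle\psi^3\rangle=3\langle X(\psi^{(1)})^2\rangle+O(|\theta|^3)=\tfrac32g_4h_2\langle X^4\cos4y\rangle+O(|\theta|^3),$$
which is impossible.

By analyticity, $\Sigma$ has arbitrarily small points at which $c,\hat\psi_1,\dots,\hat\psi_d$ are all nonzero. Approach such a point with $\langle\psi^{p-1}\rangle=0$ and $\langle\psi\rangle\uparrow0$. ∎

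## 4. The linearized operator near zero time frequency

Put $q=p\psi^{p-1}$ and
$$L(\lambda)=\lambda\partial_y+\eta\lambda^2+q+K,\qquad\mu=1/\lambda,\qquad 0\le\eta\le1.$$
The linearization of (2) at $\psi$ is $L(\partial_\tau)w=0$. The operator preserves the *periodic* and *antiperiodic* sectors, defined by $w(y+2\pi)=w(y)$ and $w(y+2\pi)=-w(y)$.

The following construction requires only that $\theta$ be small and $\langle q\rangle=0$. Set
$$b=\arccos c,\qquad a=-b,\qquad I=[b-2\pi,b],\qquad Q(y)=\int_a^yq.$$
The function $Q$ increases as $y$ moves from $a$ to either endpoint of $I$. Since $\langle q\rangle=0$, it has the same value $Z>0$ at both endpoints. With $\rho=\psi'(a)^{p-1}>0$, the evenness of $\psi$ gives $Q\sim\rho(y-a)^p$ at $a$ and $Z-Q\sim\rho(y-b)^p$ at $b$. Define, for $y\in I$,
$$\zeta=e^{-\mu Z},\qquad E(y)=e^{-\mu Q(y)-\eta\lambda(y-a)},\qquad Sg(y)=\mu\int_a^y\frac{E(y)}{E(y')}g(y')\,dy'.$$
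Then $(L-K)E=0$ and $(L-K)Sg=g$ on $I$. In the last integral,
$$0\le Q(y)-Q(y')\le Z.\tag{4}$$
Hence $|E|\lesssim1$ and $\|Sg\|_\infty\lesssim|\mu|\|g\|$ when $\operatorname{Re}\mu\ge-2$ and $|\mu|\ge1$.

Let $w=\xi E+Sg$, where $\xi\in\mathbb C$ and $g=\sum g_je^{ijy}$, and let $\hat w_j=\frac1{2\pi}\int_Iwe^{-ijy}dy$. In each sector we define a square matrix $M(\mu)$.

- In the periodic sector, $j$ runs over the integers with $|j|\le d$. Put $[w]=w(b)-w(b-2\pi)$, write $k_j=\tan\varphi_j$, and set
$$M(\xi,g)=\big([w],\ (g_j\cos\varphi_j+\hat w_j\sin\varphi_j)_j\big).$$
We regard the $\varphi_j\in[-\pi/2,\pi/2]$ as independent parameters, endpoints included.
- In the antiperiodic sector, $j=\pm\frac12$. Put $[w]=w(b)+w(b-2\pi)$ and set
$$M(\xi,g)=\big([w],\ g+\kappa\Pi w\big),$$
where $\Pi$ is the orthogonal projection in $L^2(I)$ onto $\mathcal E=\operatorname{span}(e^{\pm iy/2})$.

Let $\Delta=\det M$. The matrices have size at most $D$ and entries $O(|\mu|)$. For $\lambda\ne0$, the operator $L(\lambda):H^1\to L^2$ is Fredholm of index zero. Solving $Lw=f$ in the form $w=\xi E+S(f+g)$ by Cramer's rule gives, in each sector,
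$$\|L(\lambda)^{-1}\|_{L^2\to L^2}\lesssim|\mu|^{D+1}/|\Delta(\mu)|\qquad(\operatorname{Re}\mu\ge-2,\ |\mu|\ge1).\tag{5}$$

Let $\Omega_\pm=\{\operatorname{Re}\mu\ge-2,\ \pm\operatorname{Im}\mu\ge-2,\ |\mu|\ge4\}$. An *expansion* of a function is a series of monomials
$$\mu^\beta(\log\mu)^l\zeta^k,\qquad\beta\in\tfrac1p\mathbb Z,\quad l,k\in\mathbb Z_{\ge0},$$
with finitely many terms above any given $\beta$, whose truncations approximate the function up to any prescribed negative power of $|\mu|$.

On a vertical half-line, a nonzero expansion has the size of its largest factor $\mu^\beta(\log\mu)^l$ along some sequence. To see this, choose a sequence on which $\zeta$ is constant and is not a root of the accompanying polynomial. In particular, expansions are unique.

On $\Omega_\pm$ put
$$r=|\mu|^{-1/p},\qquad G=\Gamma(1+1/p)(\rho\mu)^{-1/p},\qquad\tilde G=e^{\pm i\pi/p}G.$$

**Lemma 4.** The entries of $M$ have expansions on $\Omega_\pm$ with $k\le1$ and $\beta\le1$. The coefficients are continuous in $\theta,\eta,\varphi,\kappa$. For fixed smooth antiperiodic $g,\chi$,
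$$\begin{aligned}
&[E]=2\zeta(1+o(1)),&&[Sg]=2\mu Gg(b)+o(|\mu|r),\\
&\int_I\chi E=2G\chi(a)+o(r),\qquad&&\int_I\chi Sg=2\mu\zeta\tilde G^2\chi(b)g(a)+o(|\mu|r^2).
\end{aligned}\tag{6}$$

*Proof.* Expand the factors $e^{-\eta\lambda(y-y')}$ in powers of $\lambda$. Parametrize each of the two arcs of $I$ by the distance $x\in[0,\ell]$ from $a$. It suffices to expand the following integrals, for smooth $F$, and to obtain the displayed leading terms:
$$\begin{aligned}
\int_0^\ell e^{-\mu Q}F&=GF(0)+\zeta\tilde GF(\ell)+o(r),\\
\int_0^\ell e^{-\mu(Z-Q)}F&=\zeta\tilde GF(0)+GF(\ell)+o(r),\\
\iint_{x'<x}e^{-\mu(Q(x)-Q(x'))}F&=c_pG^2\big(F(0,0)+F(\ell,\ell)\big)+\zeta\tilde G^2F(\ell,0)+o(r^2).
\end{aligned}\tag{7}$$
Here $c_p$ depends only on $p$. Summing over the arcs then gives (6), since $S$ has opposite orientations on the two arcs and $\chi g$ is periodic.

Each integral equals $\int_0^Ze^{-\mu\sigma}P(\sigma)\,d\sigma$ for a density $P$ that is smooth on $(0,Z)$. We claim that $P$ has termwise differentiable asymptotic series in $\sigma^{j/p-1}$ and $\sigma^{j-1}\log\sigma$ at $0$, and in $(Z-\sigma)^{j/p-1}$ at $Z$, where $j\ge1$.

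For the single integrals, use the smooth coordinates $Q^{1/p}$ and $(Z-Q)^{1/p}$ near the endpoints. For the double integral, use a partition of unity on the triangle.

- Away from the vertices, the phase and one of $x,x'$ are coordinates adapted to the boundary. The resulting density is smooth on $[0,Z]$.
- Near $(\ell,0)$, the phase is $Z-e^p-f^p$ in smooth coordinates $e,f\ge0$. By scaling, the density is $(Z-\sigma)^{2/p-1}$ times a smooth function of $(Z-\sigma)^{1/p}$.
- Near $(0,0)$ or $(\ell,\ell)$, the phase is $e^p-f^p$ with $0\le f\le e$. Taylor expand the amplitude. A remainder of high order gives a density with as many continuous derivatives at $0$ as we wish. A monomial $e^if^j$, with a cutoff $\phi$ equal to one near $0$, gives
$$\frac1p\int_0^\infty\phi(f)f^j(\sigma+f^p)^{(i+1)/p-1}\,df.$$
For large $n$, its $n$-th derivative is a multiple of $\sigma^{(i+j+2)/p-1-n}$ plus a smooth function, as one sees by removing the cutoff and scaling. Integrating $n$ times gives the claimed form.

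Now subtract from $P$ finitely many of these model terms and a polynomial, so that the remainder vanishes to high order at both endpoints. Integration by parts bounds the contribution of the remainder. For each model term, replace $[0,Z]$ by the two rays from $0$ and $Z$ in the direction $e^{\mp i\pi/4}$. Watson's lemma applies on these rays, uniformly in $\Omega_\pm$.

The singularity $\sigma^{\beta-1}$ contributes $\Gamma(\beta)\mu^{-\beta}$, and $(Z-\sigma)^{\beta-1}$ contributes $\Gamma(\beta)\zeta e^{\pm i\pi\beta}\mu^{-\beta}$. Smooth densities contribute $O(|\mu|^{-1})$, which is $o(r^2)$ because $p>2$. This proves (7).

Each coefficient involves finitely many derivatives and convergent integrals of smooth data that depend continuously on the parameters. Hence the coefficients are continuous. ∎

Thus $\Delta$ has an expansion $\sum_{k=0}^Dd_k\zeta^k$, where each $d_k$ is a series in powers and logarithms. The series $d_0$ is the asymptotic series of $\Delta$ for real $\mu\to+\infty$, so it is the same on $\Omega_+$ and $\Omega_-$.

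**Lemma 5.** Let $\theta$ be admissible and sufficiently small, and then let $\kappa>0$ be sufficiently small. For $K$ given by (3), every $\eta\in[0,1]$, and both sectors, $d_0$ has a nonzero term with $\beta\ge-3D$.

*Proof. Antiperiodic sector.* The determinant is a polynomial in $\kappa$. Multiples of $[E]$ do not contribute to $d_0$. Modulo these, the constant term vanishes and the linear term is $-\kappa[S\Pi E]$.

The kernel of $\Pi$ is $\pi^{-1}\cos((y-y')/2)$, and $\cos((b-a)/2)=c$. By (6), the linear term is therefore
$$-\frac{4c\kappa}\pi\mu G^2(1+o(1)).$$
So the coefficient of $\mu^{1-2/p}$ in $d_0$ is a nonzero multiple of $\kappa$, plus $O(\kappa^2)$ uniformly in $\eta$. It is nonzero for small $\kappa>0$.

*Periodic sector.* First consider the compact set of parameters defined by
$$\theta=0,\qquad|\varphi_j|=\pi/2\ \text{ for even }|j|\le p,\tag{8}$$
with $\eta$ and the other angles arbitrary. Fix one such parameter and let $\mu$ be real and large. Put $\epsilon=|M(\xi,g)|$ and $w=\xi E+Sg$.

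Subtract a linear function from $w$ to remove its jump, and then remove the modes with $|\varphi_j|=\pi/2$. The resulting function $\tilde w$ is periodic and differs from $w$ by $O(\epsilon)$ in $H^1(I)$. It satisfies
$$(\lambda\partial_y+\eta\lambda^2+q)\tilde w=g+O_{L^2}(\epsilon),\tag{9}$$
and $g_j=-\hat{\tilde w}_j\tan\varphi_j+O(\epsilon)$ whenever $|\varphi_j|<\pi/2$.

Write $\tilde w=w_++w_-$ according to the sign of the frequency. The function $q=p\cos^{p-1}y$ has only odd frequencies, of modulus at most $p-1$. If it couples a positive and a negative frequency, one of the two is even and has modulus less than $p$. These modes have been removed, so $(qw_+,w_-)=0$.

Pair (9) with $w_+-w_-$ and take imaginary parts. This gives
$$\lambda\sum_j|j||\hat{\tilde w}_j|^2\lesssim\epsilon\|\tilde w\|.$$
Hence $\|w\|\lesssim\mu\epsilon$, and (9) gives $|g|\lesssim\mu\epsilon$. Since $\|E\|\gtrsim\mu^{-1}$, we also get $|\xi|\lesssim\mu^3\epsilon$. Therefore $\|M^{-1}\|\lesssim\mu^3$ and $|\Delta|\gtrsim\mu^{-3D}$.

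The conclusion of the lemma thus holds on the set (8). By continuity of the coefficients, it holds on a neighbourhood of that set. As admissible $\theta$ tends to $0$, for even $|j|\le p$ we have $\hat\psi_j\to0$ and $\widehat{(\psi^p)}_j\to\widehat{(\cos^p)}_j>0$. So $|k_j|\to\infty$ for these $j$, and the parameters enter that neighbourhood. ∎

## 5. A polynomial resolvent bound

Fix $\theta$ and $\kappa$ as in Lemma 5.

**Proposition 6.** There is a positive integer $B=B(p)$ such that the following holds for all but countably many $\eta\in(0,1]$. For each $T=1,2,4,\dots$ there is $\gamma_T\in[1/T,2/T]$ with
$$\|L(\lambda)^{-1}\|_{L^2\to L^2}\lesssim T^B\qquad\text{on }\operatorname{Re}\lambda=-\gamma_T.\tag{10}$$
On this line, for each integer $k\ge0$, the solution of $L(\lambda)w=f$ satisfies
$$\|(w,\lambda w)\|_{X^{k+1}}\lesssim T^{B+1}\big(T^{k/2}\|f\|+\|f\|_{H^k}\big).\tag{11}$$

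*Proof.* Since $L(\lambda)^*=L(-\bar\lambda)$, we may prove (10) on $\operatorname{Re}\lambda=+\gamma_T$.

*Large $|\lambda|$.* The identity
$$\operatorname{Re}\big(\bar\lambda(Lw,w)\big)=\operatorname{Re}\lambda\,\big(\eta|\lambda|^2\|w\|^2+((q+K)w,w)\big)$$
gives invertibility and the bound $O(T)$ for $|\lambda|$ above a fixed constant. By the analytic Fredholm theorem, $L^{-1}$ is meromorphic on $\mathbb C\setminus\{0\}$.

*A fixed annulus.* On each half-line $\pm\omega>0$, the operators $i\omega\partial_y+q+K$ form a self-adjoint analytic family with fixed domain and compact resolvent. The eigenvalues of such a family are given by countably many real analytic functions $e_j(\omega)$ [10, Theorem VII.3.9].

Exclude those $\eta$ that are critical values of some $e_j(\omega)/\omega^2$. They form a countable set. For the remaining $\eta$, all zeros of $e_j(\omega)-\eta\omega^2$ are simple. Since $L(i\omega)$ is self-adjoint, the nonzero imaginary poles of $L^{-1}$ are then simple.

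A fixed compact annulus contains finitely many poles. The bound on it is therefore $O(T)$, provided $\gamma_T$ avoids their real parts.

*Small $|\lambda|$.* We claim that there is $R$ with the following property, in both sectors. If $\operatorname{Re}\mu\ge0$ and $|\mu|\ge R$, then the disc of radius $3/2$ about $\mu$ contains at most $R$ zeros of $\Delta$, and
$$|\Delta(\mu)|\ge R^{-1}|\mu|^{-3D}\min\{1,\operatorname{dist}(\mu,\Delta^{-1}(0))\}^D.\tag{12}$$

Otherwise there are counterexamples $\mu_n$ with $R=n$, which we may take in one quadrant. Truncate the series $d_k$ so that the error in $\Delta$ is $O(|\mu|^{-3D-1})$. By Lemma 5,
$$a_n:=\max_k|d_k(\mu_n)e^{-kZ\mu_n}|\ge|d_0(\mu_n)|\gtrsim|\mu_n|^{-3D}.$$
Each nonzero truncation satisfies $d_k(\mu_n+z)/d_k(\mu_n)\to1$ uniformly for $|z|\le2$. Along a subsequence, $\Delta(\mu_n+z)/a_n$ therefore converges uniformly on this disc to a nonzero polynomial in $e^{-Zz}$ of degree at most $D$.

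The zeros of the limit have multiplicity at most $D$. By Hurwitz's theorem, the number of zeros in $|z|\le3/2$ stays bounded, and at most $D$ of them tend to $0$. Dividing by the corresponding linear factors gives functions whose values at $0$ have a nonzero limit. This contradicts the choice of $\mu_n$ and proves the claim.

If $\operatorname{Re}\lambda\ge1/T$, then $|\mu|\le T$. Only $O(T^2)$ zeros $\mu_j$ lie within distance one of the set $\{\operatorname{Re}\mu\ge0,\ R\le|\mu|\le T\}$. Choose $\gamma_T$ at distance $\gtrsim T^{-3}$ from all the numbers $\operatorname{Re}(1/\mu_j)$, avoiding also the finitely many values above. Then
$$|\mu-\mu_j|=|\mu\mu_j|\,|\lambda-1/\mu_j|\gtrsim T^{-3}.$$
Now (5) and (12) give (10) with $B=7D+1$.

*Derivatives.* A computation on Fourier modes gives
$$\operatorname{Re}\big((\eta\lambda^2+\lambda\partial_y)v,(2\eta\lambda+\partial_y)v\big)=\operatorname{Re}\lambda\,\big(\|\eta\lambda v\|^2+\|(\eta\lambda+\partial_y)v\|^2\big).\tag{13}$$
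Also $\operatorname{Re}((q+K)v,(2\eta\lambda+\partial_y)v)=O(\|v\|^2)$ when $|\operatorname{Re}\lambda|\le2$. Apply these facts to $v=\partial_y^kw$, and put $e=\|v_y\|+|\lambda|\|v\|$. We obtain
$$T^{-1}e^2\lesssim\|w\|_{H^k}^2+\big(\|w\|_{H^{k-1}}+\|f\|_{H^k}\big)e.$$
The $H^{k-1}$ term comes from $[\partial_y^k,q]$ and is absent if $k=0$. Interpolation and Young's inequality give $e\lesssim T^{(k+1)/2}\|w\|+T\|f\|_{H^k}$. With (10), this proves (11). ∎

## 6. A decaying linear solution with growing Sobolev norms

Fix $\eta$ as in Proposition 6 and an integer $s\ge s_p:=2B+15$. Set
$$m=\lceil s/2\rceil+B+6,\qquad\alpha=(m-3)/2.$$
Then
$$\alpha\ge B+2,\qquad s/2+B+3\le2\alpha<s.\tag{14}$$

**Proposition 7.** The equation $L(\partial_\tau)w_*=0$ has a real solution with $W_*=(w_*,\partial_\tau w_*)\in C([0,\infty);X^s)$ and
$$\|W_*\|_{X^1}\lesssim(1+\tau)^{-\alpha},\qquad\|W_*\|_{X^s}\lesssim(1+\tau)^{s/2-\alpha}.\tag{15}$$
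For $0\le s'\le s$ and all large $\tau$, it satisfies $\|w_*(\tau)\|_{H^{s'}}\gtrsim\tau^{(s'-m)/2}$.

*Proof.* **Step 1: construction.** We work in the antiperiodic sector. Choose $\nu\in(1,2)$ so that $\Delta$ has no zero on the line $\mu=-\nu+in$, $n\in\mathbb R$. On this line $|\zeta|$ is constant.

Let $\chi_a,\chi_b\in\mathcal E$ be the real functions with values $(1,0)$ and $(0,1)$ at $(a,b)$. Use $(\xi,g(a),g(b))$ as unknowns, and test $g+\kappa\Pi w$ against $\chi_a$ and $\chi_b$. Divide the last two columns of the resulting matrix by $2\mu G$, and its last two rows by $2\kappa G$. By (6), and because $|\mu|r^2\to\infty$, the matrix becomes
$$\begin{pmatrix}2\zeta&0&1\\1&0&0\\0&\frac12\zeta e^{\pm2\pi i/p}&0\end{pmatrix}+o(1)\qquad(n\to\pm\infty).\tag{16}$$
In particular,
$$\Delta=c_\pm\mu^{2-4/p}\zeta\,(1+o(1)),\qquad c_\pm\ne0.\tag{17}$$

Take the real $f\in\mathcal E$ with $\int_I\chi_af=1$ and $\int_I\chi_bf=0$. Then $w_\mu:=L(1/\mu)^{-1}f=\xi E+Sg$, where $M(\xi,g)=(0,f)$. By (16),
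$$\xi=\frac{1+o(1)}{2\kappa G},\qquad g(a)=o\Big(\frac1{|\mu|r^2}\Big),\qquad g(b)=O\Big(\frac1{|\mu|r^2}\Big).\tag{18}$$
The function $w_\mu$ is smooth and antiperiodic, and its equation gives $\|w_\mu\|_{H^k}\lesssim|\mu|^{k+1}$. Define
$$w_*(\tau)=\int_{\mathbb R}e^{\tau/\mu}\mu^{-m}w_\mu\,dn.$$
This function is real, by conjugation symmetry. It solves the linearized equation because $\int e^{\tau/\mu}\mu^{-m}dn=0$, as one sees by closing the contour to the left. Finally,
$$\|W_*(\tau)\|_{X^1}\lesssim\int e^{-\nu\tau/|\mu|^2}|\mu|^{2-m}\,dn\lesssim(1+\tau)^{-\alpha}.$$

**Step 2: $W_*(0)\in X^s$.** It suffices to bound
$$\int_{\mathbb R} e^{\epsilon\mu^2}\mu^{-m'}w_\mu\,dn,\qquad m'\in\{m,m+1\},\tag{19}$$
in $H^s$, uniformly for $0<\epsilon\le1$. These functions are smooth and antiperiodic, so a bound in $H^s(I)$ is enough. Only the half-lines $\pm n\ge R$, with $R$ large, need attention.

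By (17) and the remark on uniqueness of expansions, every other term in the expansion of $\Delta$ has $\beta<2-4/p$. Expand $1/\Delta$ in a geometric series and apply Cramer's rule. On each half-line, $\xi$ and $g_{\pm1/2}$ are then finite sums of multiples of
$$\mu^\beta(\log\mu)^l\zeta^k,\qquad\beta\le2,\quad k\in\mathbb Z,$$
up to errors $O(|\mu|^{-s-3})$. The errors contribute a bounded amount to (19).

Each remaining term is a multiple of $e^{\epsilon\mu^2}\mu^{\beta-m'}(\log\mu)^lY$, where $Y=\zeta^kE$ or $Y=\zeta^kSe^{\pm iy/2}$. By (4), we have $|\zeta^k|\lesssim1$ and $\|Y\|_\infty\lesssim|\mu|$ to the right of the half-line if $k\ge0$, and to its left if $k\le-1$.

Rotate the half-line about its endpoint by $\pi/8$ towards that side. The Gaussian factor justifies the rotation and has modulus at most one on the new ray. Far out on that ray, $|\operatorname{Re}\lambda|\gtrsim|\lambda|$.

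The function $\lambda Y'+(\eta\lambda^2+q)Y$ is bounded in $H^s(I)$. Differentiate it $j$ times, pair with $Y^{(j+1)}$, and take real parts. Since $q$ vanishes at the endpoints of $I$,
$$\operatorname{Re}(qY^{(j)},Y^{(j+1)})=-\tfrac12\int_Iq'|Y^{(j)}|^2.$$
It follows that
$$\|Y^{(j+1)}\|\lesssim|\mu|^{1/2}\|Y\|_{H^j(I)}+|\mu|\big(\|Y\|_{H^{j-1}(I)}+1\big),$$
with no $H^{j-1}$ term if $j=0$. By induction, $\|Y\|_{H^s(I)}\lesssim|\mu|^{1+s/2}$.

The integrand on the ray is therefore $O(|\mu|^{4+s/2-m})$ in $H^s(I)$, which is integrable. Thus $W_*(0)\in X^s$, and linear well-posedness gives $W_*\in C([0,\infty);X^s)$.

**Step 3: the upper bound.** For $v=\partial_y^{s-1}w_*$, put
$$\mathcal H=\|\eta v_\tau\|^2+\|\eta v_\tau+v_y\|^2+2\eta((q+K)v,v).$$
The time-dependent version of (13) gives
$$\mathcal H'=(q'v,v)-2\big([\partial_y^{s-1},q]w_*,\,2\eta v_\tau+v_y\big).$$
By interpolation, both $|\mathcal H'|$ and $\|v\|^2$ are $O(\|w_*\|^{2/s}\|W_*\|_{X^s}^{2-2/s})$. Hence $\mathcal S(\tau)=1+\sup_{[0,\tau]}\|W_*\|_{X^s}$ satisfies
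$$\mathcal S^2\lesssim\mathcal S^{2-2/s}\Big(1+\int_0^\tau(1+\tau')^{-2\alpha/s}d\tau'\Big).$$
Since $2\alpha<s$, this proves (15).

**Step 4: the lower bound.** Fix a compact interval $I_0\subset(a,b)$, a point $y_0$ in its interior, and $J=m+1$. On $I_0$ we have $q>0$, and the function
$$\sum_{j=0}^{J}\big(-q^{-1}(\lambda\partial_y+\eta\lambda^2)\big)^j(g/q)$$
solves $(L-K)w=g$ up to an error $O(|\lambda|^{J+1})$ in $C^J$. Correcting this error by integration from $y_0$ gives an exact solution $R_\mu$ that is bounded in $C^J(I_0)$, uniformly on the line $\operatorname{Re}\mu=-\nu$. Thus
$$w_\mu=\tilde\xi(\mu)E+R_\mu\qquad\text{on }I_0.$$

The one-dimensional calculation in Lemma 4, with one regular endpoint, and (18) give
$$Sg(y_0)=O(|\mu|r|g(a)|)+o(|\mu|r)|g|=o(1/r).$$
Evaluating at $y_0$, we conclude that $\tilde\xi=(1+o(1))/(2\kappa G)$.

Let $\sigma_0=Q(y_0)$. Choose a smooth $\chi$ supported in the interior of $Q(I_0)$ with $\chi(\sigma_0)=1$. Put
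$$n_0=(\tau/\sigma_0)^{1/2},\qquad\Psi=\chi(Q)\,Q'\,e^{(in_0-\nu)Q}\quad\text{on }I_0.$$
Integration by parts and interpolation give
$$\Big|\int_{I_0}\Psi w\Big|\lesssim n_0^{-s'}\|w\|_{H^{s'}(I_0)}\qquad(s'\ge0).\tag{20}$$
In particular, the $R_\mu$ contribute $O(n_0^{-m-1})$ to $\int_{I_0}\Psi w_*(\tau)$.

Write $n=n_0+k$. After the substitution $\sigma=Q(y)$, the integral $\int_{I_0}\Psi E$ decays faster than any power of $|k|$, uniformly in $n_0$. For fixed $k$, as $\tau\to\infty$, it tends to $\hat\chi(k)=\int\chi(\sigma)e^{-ik\sigma}d\sigma$, and
$$\tau/\mu=-i\sigma_0n_0+\sigma_0(ik-\nu)+o(1).$$
Moreover $|e^{\tau/\mu}|\le1$ and $n_0/|\mu|\lesssim1+|k|$. Dominated convergence gives, for some $C'>0$,
$$n_0^{m-1/p}\Big|\int_{I_0}\Psi w_*(\tau)\Big|\longrightarrow C'\Big|\int\hat\chi(k)e^{ik\sigma_0}dk\Big|=2\pi C'.$$
With (20), this yields $\|w_*(\tau)\|_{H^{s'}}\gtrsim n_0^{s'-m}$. ∎

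## 7. The nonlinear solution

**Proposition 8.** For all small $\varepsilon>0$, equation (2) has a real $4\pi$-periodic solution $v=\psi+\varepsilon w_*+w_1$ on $[0,\infty)$, where $W_1=(w_1,\partial_\tau w_1)$ is continuous in $X^s$ and
$$\|W_1\|_*:=\sup_{\tau\ge0}\big((1+\tau)^\alpha\|W_1\|_{X^1}+\|W_1\|_{X^s}\big)\le\varepsilon.$$

*Proof.* Let $T$ be dyadic. Let $F$ be a real, bounded, $H^{s-1}$-valued function supported in $[T-1,2T-1]$, and put $\hat F(\lambda)=\int e^{-\lambda\tau}F\,d\tau$. Define, in the sense of Plancherel,
$$w(\tau)=\frac1{2\pi i}\int_{\operatorname{Re}\lambda=-\gamma_T}e^{\lambda\tau}L(\lambda)^{-1}\hat F(\lambda)\,d\lambda,\qquad\mathcal G_TF=(w,w_\tau).$$
Then $w$ is real and $L(\partial_\tau)w=F$ on $\mathbb R$.

The weight $e^{\gamma_T\tau}$ is at most $e^4$ on the support of $F$. So (11) and Plancherel's theorem bound $e^{\gamma_T\tau}\mathcal G_TF$ in $L^2(\mathbb R;X^{k+1})$. Apply the usual linear energy estimate on unit time intervals and average over the starting time. This shows that $\mathcal G_TF$ is continuous in $X^s$ and that, for $k\in\{0,s-1\}$ and $\tau\ge0$,
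$$\|\mathcal G_TF(\tau)\|_{X^{k+1}}\lesssim e^{-\tau/T}\,T^{B+2}\sup_{\tau'}\big(T^{k/2}\|F(\tau')\|+\|F(\tau')\|_{H^k}\big).\tag{21}$$

Put $\mathcal N(w)=(\psi+w)^p-\psi^p-qw$. We look for a fixed point of
$$\Phi(W_1)=-\sum_{T=1,2,4,\dots}\mathcal G_T\big(\mathbf 1_{[T-1,2T-1)}\,\mathcal N(\varepsilon w_*+w_1)\big)$$
in the ball $\|W_1\|_*\le\varepsilon$. For $w=\varepsilon w_*+w_1$, the tame product estimate and (15) give
$$\|\mathcal N(w)\|\lesssim\varepsilon^2(1+\tau)^{-2\alpha},\qquad\|\mathcal N(w)\|_{H^{s}}\lesssim\|w\|_{H^1}\|w\|_{H^s}\lesssim\varepsilon^2(1+\tau)^{s/2-2\alpha}.$$
By (21) and (14),
$$\|\Phi(W_1)(\tau)\|_{X^1}\lesssim\varepsilon^2\sum_Te^{-\tau/T}T^{B+2-2\alpha}\lesssim\varepsilon^2(1+\tau)^{-\alpha},$$
$$\|\Phi(W_1)(\tau)\|_{X^s}\lesssim\varepsilon^2\sum_TT^{B+2+s/2-2\alpha}\lesssim\varepsilon^2.$$
The polynomial $\mathcal N$ has no constant or linear term. The same estimates applied to differences therefore show that $\Phi$ has Lipschitz constant $O(\varepsilon)$ on the ball. For small $\varepsilon$ it is a contraction, and its fixed point satisfies $L(\partial_\tau)w=-\mathcal N(w)$, which is (2) for $v=\psi+w$. ∎

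Set $C_p=(B+7)/2$. Then $(s'-m)/2\ge s'/2-s/4-C_p$ and $s/2-\alpha\le s/4$. Since $\psi$ and $W_1$ are bounded, Proposition 7 shows that $v$ has all the growth properties stated in Theorem 1.

## 8. Proof of Theorem 1

It remains to place arbitrarily small waves $\psi$ in a single equation (1). Trigonometric polynomials are dense in $\mathcal V$, so fix one, $V^\flat\in\mathcal V$. Choose primes $\ell_1<\ell_2<\cdots$, with $\ell_1$ large and greater than both $2d$ and the degree of $V^\flat$.

By Lemmas 3 and 5, there are parameters $(\theta_n,\kappa_n)$ to which Lemma 5 applies and whose multipliers satisfy
$$k_0^{(n)}\ge e^{\ell_n^2},\qquad\sup_n\sup_{j\ne0}|k_j^{(n)}|<\infty.$$
For $V_0>0$ close to $V_0^\flat$, put
$$N_n=2\ell_n,\qquad A_n^{p-1}=\frac{V_0}{k_0^{(n)}},\qquad\eta_n=\frac{A_n^{p-1}}{4N_n^2}\in(0,1].$$
For all but countably many $V_0$, Proposition 6 applies to every $(\theta_n,\kappa_n,\eta_n)$. Fix such a $V_0$ and define
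$$V(x)=V^\flat(x)+V_0-V_0^\flat+\sum_{n\ge1}A_n^{p-1}\sum_{1\le|j|\le2d}k^{(n)}_{j/2}\,e^{ij\ell_nx}.\tag{22}$$
The $n$-th block has coefficients $O(e^{-\ell_n^2})$ and frequencies at most $2d\ell_n$. Hence $V$ is real, even and entire. It is arbitrarily close to $V^\flat$ in $C^\infty$ if $\ell_1$ is large and $V_0$ is close to $V_0^\flat$.

No nonzero frequency of $V^\flat$, or of any block other than the $n$-th, is divisible by $\ell_n$. On $2\pi/\ell_n$-periodic functions, equation (1) is therefore exactly (2) with $A=A_n$, $N=N_n$, $\eta=\eta_n$ and the multiplier (3) of $(\theta_n,\kappa_n)$.

Let $s\ge s_p$ and $\delta>0$ be given. The profiles $\psi_n$ are bounded in every $H^k$, and $A_nN_n^s\to0$. Choose $n$ so that the travelling wave $A_n\psi_n(N_n(x+t))$ has $X^s$ norm less than $\delta/2$. Then apply Proposition 8 with $\varepsilon$ so small that $\|U(0)\|_{X^s}<\delta$.

The time $\tau$ is a fixed positive multiple of $t$, and $s_p$ and $C_p$ do not depend on $n$. This proves the growth bounds. If $s$ and $\delta$ are fixed in advance, we may stop the sum in (22) at this $n$, which gives a trigonometric polynomial. ∎

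## References

1. J. Bourgain, *On the growth in time of higher Sobolev norms of smooth solutions of Hamiltonian PDE*, Internat. Math. Res. Notices (1996), 277–304.
2. J. Bourgain, *Problems in Hamiltonian PDE's*, Geom. Funct. Anal., Special Volume (2000), 32–56.
3. X. Chen, *Infinite cascades for the defocusing cubic half-wave equation on the torus*, arXiv:2609.24930.
4. X. Chen, *Infinite cascades for the defocusing cubic nonlinear Schrödinger equation on the square torus*, arXiv:2611.24906.
5. J. Colliander, M. Keel, G. Staffilani, H. Takaoka, T. Tao, *Transfer of energy to high frequencies in the cubic defocusing nonlinear Schrödinger equation*, Invent. Math. 181 (2010), 39–113.
6. P. Gérard, S. Grellier, *Effective integrable dynamics for a certain nonlinear wave equation*, Anal. PDE 5 (2012), 1139–1155.
7. F. Giuliani, *Transfers of energy through fast diffusion channels in some resonant PDEs on the circle*, arXiv:2009.04228.
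8. M. Guardia, *Growth of Sobolev norms in the cubic defocusing nonlinear Schrödinger equation with a convolution potential*, arXiv:1211.1267.
9. Z. Hani, *Long-time instability and unbounded Sobolev orbits for some periodic nonlinear Schrödinger equations*, arXiv:1210.7509.
10. T. Kato, *Perturbation Theory for Linear Operators*, 2nd ed., Springer, 1976.
11. B. Langella, A. Maspero, F. Murgante, S. Terracina, *Transfer of energy for pure-gravity water waves with constant vorticity*, arXiv:2604.08343.
12. A. Maspero, F. Murgante, *One dimensional energy cascades in a fractional quasilinear NLS*, arXiv preprint, 2024.
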